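\documentclass[12pt,reqno,letterpaper]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage{geometry}
\usepackage{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\A}{\mathbb A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cH}{\mathcal H}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\abs}[1]{\lvert #1\rvert}

\title[Weak solutions for KP and modified KP equations]
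{Nonuniqueness at and above the product threshold for KP-I and modified KP
equations, and uniqueness for KP-II}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct non-unique weak solutions of third-order KP equations whose
nonlinearity is an integrable function. For KP-I, on both $\T^2$ and
$\R^2$, uniqueness fails in $C_tH^s$ for some $s>0$ and for every
sufficiently regular datum. For modified KP-I and modified KP-II on $\T^2$
it fails in $C_tW^{s,3}$ for some $s>0$. For modified KP-I on $\R^2$ it
fails in $C_t(L^3\cap H^{s,0})$ for every $s<1/2$. Earlier constructions
reached $C_tL^p$ only for $p<2$ and $p<3$, respectively. The sign of the
quadratic equation matters: we prove that KP-II on $\R^2$ has at most one
solution in $C_tH^{s,0}$ for every $s>0$, and that fifth-order KP-II has at
most one in $C_tL^2$. The first range is optimal up to its endpoint, and the
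second is optimal.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Equations and weak solutions}

Let $\Omega$ be $\T^2=(\R/\Z)^2$ or $\R^2$. We study
\begin{equation}\label{eq:KP}
 \partial_tu+(-1)^{(d+1)/2}\partial_x^du
 +\kappa\partial_x^{-1}\partial_y^2u+\partial_x(u^r)=0
\end{equation}
with $d\in\{3,5\}$, $r\in\{2,3\}$ and $\kappa=\pm1$. The sign $\kappa=-1$
is KP-I, the sign $\kappa=1$ is KP-II, and the equation is called modified
when $r=3$. Unless stated otherwise, $d=3$. We abbreviate $C([0,T];X)$ to
$C_tX$. The space $H^{s,0}$ measures regularity in $x$ only.

\begin{definition}\label{def:weak}
A \emph{weak solution} of \eqref{eq:KP} is a real function
$u\in C_t(L^2\cap L^r)(\Omega)$, with zero $x$-mean if $\Omega=\T^2$, which
satisfies the $x$-derivative of \eqref{eq:KP} in distributions. Here $u^r$
is the pointwise power. For $d=3$ the condition reads
\begin{equation}\label{eq:local}
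 Du+\partial_x^2(u^r)=0,\qquad
 D:=\partial_t\partial_x+\partial_x^4+\kappa\partial_y^2 .
\end{equation}
\end{definition}

Nothing is lost by differentiating. We use the characters
$e^{i(\xi x+\eta y)}$, so that periodic frequencies lie in $2\pi\Z$.
Division by $\xi$ shows that Definition~\ref{def:weak} is equivalent to
Duhamel's formula
\begin{equation}\label{eq:Duhamel}
 \widehat u(t)=e^{it\omega}\widehat u(0)
 -i\xi\int_0^te^{i(t-t')\omega}\widehat{u^r}(t')\,dt',
 \qquad \omega=\xi^d-\kappa\frac{\eta^2}{\xi},
\end{equation}
for almost every $(\xi,\eta)$ with $\xi\neq0$. We write $S(t)$ for the
multiplier $e^{it\omega}$.

\subsection{Cauchy theory and singular solutions}

Smooth data have smooth local solutions by the energy method \cite{IN}.
KP-II is globally well posed in $L^2$ \cite{Bourgain}, and on $\R^2$ it is
locally well posed in $H^{-1/2,0}$ \cite{HHK}. Uniqueness in these theorems
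refers to an auxiliary space. The best unconditional results that we know
on $\R^2$ are due to Guo--Molinet \cite{GM}, who treat third-order KP-I and
KP-II in $H^{s,0}$ for $s>3/4$, and to Patterson \cite{Patterson}, who
treats the fifth-order equations for $s>0$.

The closest earlier work is that of Radu \cite{Radu}. For all $d,r,\kappa$
and both domains, he constructs nonzero solutions with compact time support
in $C_tL^p$ for every $p<r$. His quadratic solutions lie in
$C_t(H^{s,0}\cap H^s)$ for $s<0$. One of his cubic families lies in
$C_tH^s$ for $s<1/3$, and the other in $C_t(H^{s,0}\cap H^{s/2})$ for
$s<1/2$. These spaces lie below the threshold $L^r$ at which $u^r$ is
integrable, so the nonlinearity is defined by an absolutely convergent
Fourier convolution and the solutions are called \emph{singular}. The
constructions for Schr\"odinger equations \cite{Christ,Peng}, for
generalized KdV \cite{GMPR} and for a semilinear wave equation \cite{QZ}
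also use a generalized product. For stationary periodic KP-I the threshold
cannot be reached, since $L^2$ solutions are smooth \cite{Radu}. We show
that time-dependent solutions can cross it.

\subsection{Main results}

In the next two theorems, $s_0>0$ is an absolute constant.

\begin{theorem}[Periodic nonuniqueness]\label{thm:periodic}
Let $d=3$ and $(r,\kappa)\in\{(2,-1),(3,-1),(3,1)\}$. Let $J\subset(0,T)$
be an open interval. Let $\bar u\in C^\infty([0,T]\times\T^2)$ be real, have
zero $x$-mean, and solve \eqref{eq:KP} for $t$ outside a compact subset of
$J$. For every $\nu>0$ there is a weak solution $u$ with
\[
 u\in C_tW^{s_0,r}(\T^2),\qquad \supp_t(u-\bar u)\Subset J,\qquad
 \norm{u-\bar u}_{C_tL^1}<\nu .
\]
\end{theorem}

In particular, $u\in C_tL^p$ for some $p>r$. Taking
$\bar u=h(t)\cos(2\pi x)\cos(2\pi y)$ with $h\in C_c^\infty(J)$ gives
infinitely many solutions with compact time support and
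$\partial_yu\not\equiv0$. Taking $\bar u$ equal to a smooth solution near
$t=0$ and to zero near $t=T$ shows that every smooth datum with zero
$x$-mean has infinitely many weak solutions.

\begin{theorem}[Whole-space nonuniqueness]\label{thm:plane}
Let $d=3$ and $\kappa=-1$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item Let $r=2$ and let $u_{\rm in}\in H^6(\R^2)$ be real. There is $T>0$
such that, for every nonempty open $\cO\subset(0,T)\times\R^2$, there are
infinitely many weak solutions $u\in C_tH^{s_0}(\R^2)$ with
$u(0)=u_{\rm in}$. Each is the sum of a function in $C_tH^5$ and a function
with compact support in $\cO$.
\item Let $r=3$, let $\cO\subset(0,T)\times\R^2$ be open, and let
$\bar V\in C_c^\infty(\cO)$ be real. For every $\nu>0$ there is a weak
solution with compact support in $\cO$ such that
\[
 u\in C_tL^3\cap\bigcap_{s<1/2}C_t\bigl(H^{s,0}\cap H^{s/2}\bigr),\qquad
 \norm{u-\partial_x^2\bar V}_{C_tL^2}<\nu .
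\]
\end{enumerate}
\end{theorem}

The solutions in (ii) have the Sobolev regularity of the second cubic
family in \cite{Radu} and also belong to the scaling-critical space $L^3$.
For small $\cO$, periodization gives the same conclusion on $\T^2$.

The whole-space solutions of \cite{Radu} have compact time support and a
gap in their $x$-frequencies. Part (i) asserts neither property, because
neither is possible in $L^2$.

\begin{proposition}\label{prop:rigid}
Let $r=2$, let $d$ and $\kappa$ be arbitrary, and let $u$ be a weak
solution on $[0,T]\times\R^2$. If $u(0)=u(T)=0$, or if $\widehat u$ vanishes
on a strip $\abs\xi<c_0$ at all times, then $u\equiv0$.
\end{proposition}

The restriction to KP-I in Theorem~\ref{thm:plane}(i) is also necessary.

\begin{theorem}[Uniqueness for KP-II]\label{thm:unique}
Let $r=2$ and $\kappa=1$. Assume that $d=3$ and $s>0$, or that $d=5$ and
$s=0$. Two weak solutions in $C_tH^{s,0}(\R^2)$ with the same initial datum
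coincide.
\end{theorem}

For $d=3$ this lowers the exponent $3/4$ of \cite{GM} to $0$. For $d=5$ it
settles, for KP-II, the endpoint left open by \cite{Patterson,Radu}. By
\cite{Radu}, neither statement extends to singular solutions with $s<0$.
Thus, for third-order quadratic KP on $\R^2$, unconditional uniqueness
holds at every positive regularity if and only if the equation is KP-II.

Several cases remain open. We do not decide uniqueness for third-order
KP-II in $C_tL^2(\R^2)$, for quadratic KP-II on $\T^2$, for modified KP-II
in $C_tL^3(\R^2)$, or for the other fifth-order equations in $C_tL^r$. Our
$s_0$ is small, and the KP-I threshold on $\R^2$ is only located in
$[s_0,3/4]$. For periodic modified KP-II we gain integrability over
\cite{Radu}, but we do not match its Sobolev exponents.

\subsection{Travelling strips and point singularities}

The error in \cite{Radu} is measured in a space of very negative order,
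where dispersion is harmless. To reach $L^r$, the error must be small in
$L^1$. The perturbation must then almost solve the linear equation while
its $r$th power has a prescribed average. We use three such perturbations.

For KP-I, the $x$-component of the group velocity vanishes on the parabola
$\eta=\sqrt3\,\xi^2$. A wave with such a frequency can be confined to thin
horizontal strips that travel in $y$, and its amplitude may depend freely
on $x$. The thinness makes the linear errors small in $L^1$. The speed
allows the oscillation of $w^2$ to be removed by a time derivative. KP-II
has no such parabola.

For the periodic modified equations, we treat each $x$-frequency $n$ of the
error separately. For either sign of $\kappa$ there are nearly resonant
phases $\Phi$ and $2\Phi-nx$, with $\abs\eta$ of order $\xi^{5/2}$. Their
cubic interaction produces the frequency $n$. The self-interaction of these
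waves is as large as the error, so we keep their height constant and absorb
it in a shift of the frequencies.

For modified KP-I on $\R^2$, the fundamental solution of the stationary
operator just fails to be in $L^3$. We damp it by a logarithmic factor.

The framework of subsolutions comes from De Lellis--Sz\'ekelyhidi
\cite{DS}, and the intermittent iteration from Buckmaster--Vicol \cite{BV}.
Travelling concentrated profiles with temporal correctors appear in
\cite{BV} and in Modena--Sattig \cite{MSa}. The logarithmic profile is
modelled on the singular stationary solutions that Ni--Sacks \cite{NS} used
for the doubly critical heat equation. The proof of
Theorem~\ref{thm:unique} follows Zhou's strategy for KdV \cite{Zhou}: a
crude bound in a Bourgain space is read off from the equation and then
improved.

\section{Preliminary estimates}

We write $\norm\cdot_{1/3}$ for the H\"older norm of order $1/3$ in
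$(t,x,y)$, including the supremum norm. On $\T^2$, the operator
$\mathbb P_{x\neq0}$ removes the $x$-mean, and $\partial_x^{-1}$ is zero on
functions independent of $x$. In Sections~\ref{sec:quad} and
\ref{sec:cubic}, $\La$ is larger than an absolute constant,
\[
 \eps=\La^{-1},
\]
and $C$ and all implicit constants are absolute.

The first lemma is a form of the improved H\"older inequality of
\cite{MSz}. A bar denotes the mean of a periodic function.

\begin{lemma}\label{lem:dec}
Let $\Theta\in L^1(\T)$, $\mu\in\N$ and $y_0\in\R$. If $g\in C^1(\T)$ or
$g\in C_c^1(\R)$, then
\[
 \Bigl|\int g(y)\Theta(\mu y+y_0)\,dy-\overline\Theta\int g\,dy\Bigr|
 \le2\mu^{-1}\norm\Theta_{L^1(\T)}\norm{g'}_{L^1}.
\]
\end{lemma}

\begin{proof}
The function $\Theta-\overline\Theta$ has a periodic primitive bounded by
$2\norm\Theta_{L^1}$. Integrate by parts.
\end{proof}

On $\R^2$, a small part of the error will be absorbed by a regular solution
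of the forced equation.

\begin{lemma}\label{lem:forced}
Let $\kappa=-1$ and let $u_{\rm in}\in H^6(\R^2)$ be real. There are
$T,K_0>0$ with the following property. For each real $F$ with
$\norm F_{C_tH^6}\le1$, there is a real solution $Z[F]\in C_tH^5$ of
\[
 DZ+\partial_x^2(Z^2)=\partial_xF,\qquad Z(0)=u_{\rm in},
\]
and these solutions satisfy
\[
 \norm{Z[F]}_{L^\infty_tH^6}+\norm{Z[F]}_{1/3}\le K_0,\qquad
 \norm{Z[F]-Z[F']}_{C_tL^2}\le K_0\norm{F-F'}_{C_tL^2}.
\]
\end{lemma}

\begin{proof}
Let $\Pi_n$ be the sharp projection onto frequencies of size at most $n$,
and solve
\[
 Z_n=S(t)\Pi_nu_{\rm in}
 +\int_0^tS(t-t')\Pi_n\bigl(F-\partial_x(Z_n^2)\bigr)\,dt'.
\]
The group is unitary on every $H^k$, so it drops out of the energy
identities. The usual commutator estimate gives
$\frac d{dt}\norm{Z_n}_{H^6}\lesssim\norm{Z_n}_{H^6}^2+1$, and hence a
uniform bound on some interval $[0,T]$. The $L^2$ energy estimate for
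differences shows that $(Z_n)$ is Cauchy in $C_tL^2$, and it gives the
Lipschitz bound. Interpolation gives convergence in $C_tH^5$.

Only H\"older continuity in time remains. The equation bounds
$\partial_t\partial_xZ$ in $L^\infty_tH^2$. So the part of $Z(t+h)-Z(t)$
with $\abs\xi>\varrho$ is $O(\abs h/\varrho)$ in $L^\infty$. By
Cauchy--Schwarz on the Fourier side, the remaining part is
$O(\varrho^{1/2}\sup_t\norm Z_{H^1})$. Take $\varrho=\abs h^{2/3}$.
\end{proof}

\section{The quadratic step}\label{sec:quad}

In this section $\kappa=-1$. A \emph{subsolution} is a real pair $(u,R)$
with
\begin{equation}\label{eq:sub}
 Du+\partial_x^2(u^2+R)=0,\qquad R\ge0.
\end{equation}
Let $\cO$ be either $J\times\T^2$ or an open box in $(0,T)\times\R^2$ with
sides at most one.

\begin{proposition}\label{prop:quad}
Let $u,R$ be real with $\norm u_{1/3}+\norm R_{1/3}\le\La$. Let $R\ge0$
have compact support in $\cO$. There are a compact set
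$\Sigma\subset\{R\ge\eps\}$, smooth real functions $w,G$ supported in
$\Sigma$, and a function $R^\sharp$ such that $w$ has zero $x$-mean and
\begin{gather}
 Dw+\partial_x^2(2uw+w^2+R^\sharp-R)=\partial_xG,\label{eq:quad-id}\\
 R^\sharp=R\ \text{ off }\Sigma,\qquad
 R^\sharp\ge\eps\ \text{ on }\Sigma,\qquad
 \norm{R^\sharp}_{C_tL^1}\lesssim\eps,\label{eq:quad-R}\\
 \norm w_{C_tL^2}^2\lesssim\norm R_{C_tL^1}+\eps,\qquad
 \norm w_{C_tL^1}\le\eps,\label{eq:quad-w}\\
 \norm G_{C_tH^6}\le(\La+\norm w_{L^\infty})^{-6},\qquad
 \norm w_{1/3}+\norm G_{1/3}+\norm{R^\sharp}_{1/3}\le\La^C.
 \label{eq:quad-G}
\end{gather}
\end{proposition}

\begin{proof}
Mollify $R$ in space-time at scale $\ell=(10\La^2)^{-3}$, so that
$\abs{R_\ell-R}\le\eps/10$. Fix smooth functions $f,g$ on $\R$ as follows.
The function $f$ vanishes on $(-\infty,3]$, satisfies
$0\le f(\sigma)\le\sqrt{\sigma-2}$ on $[3,4]$, and equals $\sqrt{\sigma-2}$
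on $[4,\infty)$. The function $g$ takes values in $[0,1]$, vanishes on
$(-\infty,2]$, and equals one on $[3,\infty)$. Put
\[
 a=\eps^{1/2}f(R_\ell/\eps),\qquad \chi=g(R_\ell/\eps),\qquad
 \Sigma=\{R_\ell\ge2\eps\}.
\]
Then $\chi=1$ on $\supp a$, $\supp\chi\subset\Sigma$, and
\begin{equation}\label{eq:buffer}
 0\le R-a^2\le5\eps\ \text{ everywhere},\qquad
 R-a^2\ge\tfrac32\eps\ \text{ on }\Sigma .
\end{equation}
The finitely many derivatives of $a$ and $\chi$ used below are bounded by
$\La^C$.

\subsubsection*{The perturbation}
We shall take $M\in\N$ comparable to a large power of $\La$, and then
$N\in2\pi\N$ comparable to a large power of $M$. Choose $\eta\in2\pi\Z$
with $\abs{\eta-\sqrt3N^2}\le\pi$, and set
\[
 \tau=N^3+\frac{\eta^2}N,\qquad c=\frac{2\eta}N,\qquad
 \Phi=Nx+\eta y+\tau t,\qquad \theta=M(y+ct).
\]
Note that $c\simeq N$ and $\tau-4N^3=O(N)$.

Fix $\phi_0\in C_c^\infty(-1,1)$ with $\int\phi_0^2=1$. Fix
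$\psi_0\in C_c^\infty(-2,2)$ with $0\le\psi_0\le1$ and $\psi_0=1$ on
$[-1,1]$. Let $\phi$ and $\psi$ be the $1$-periodizations of
$M^{1/2}\phi_0(M\cdot)$ and $M\psi_0(M\cdot)$. Then
\begin{equation}\label{eq:profiles}
 \overline{\phi^2}=1,\qquad \overline\psi\le4,\qquad
 \abs\phi\lesssim M^{-1/2}\psi .
\end{equation}
Let $\Psi_1,\Psi_2$ be the mean-zero periodic primitives of $\phi^2-1$ and
$\psi-\overline\psi$. All four profiles are evaluated at $\theta$. Define
\begin{gather*}
 b=\sqrt2\,a\phi,\qquad
 V=-\frac b{N^2}\cos\Phi-\frac{b^2}{24N^4}\cos2\Phi,\\
 \zeta=-\frac1{Mc}\Bigl(a^2\Psi_1+\frac\eps{16}\chi\Psi_2\Bigr),\qquad
 w=\partial_x^2V+\partial_x\zeta .
\end{gather*}
A spatial derivative of $b$ costs at most $M^C$, and a time derivative at
most $NM^C$. In particular,
\begin{equation}\label{eq:w-main}
 w=b\cos\Phi+O(M^C/N),\qquad
 w^2=a^2\phi^2+\tfrac12b^2\cos2\Phi+O(M^C/N).
\end{equation}

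\subsubsection*{Oscillation error}
Put
\[
 R_O=a^2(\phi^2-1)+\frac\eps{16}\chi(\psi-\overline\psi),\qquad
 G=D\zeta+\partial_xR_O .
\]
When $\partial_t$ falls on the profiles in $\zeta$, it produces $-R_O$.
Every term of
\[
 G=\partial_x(\partial_t\zeta+R_O)+\partial_x^4\zeta-\partial_y^2\zeta
\]
therefore keeps the factor $1/c$, and $\norm G_{C_tH^6}\le M^C/N$. Since
$Dw=\partial_x^2(DV-R_O)+\partial_xG$, identity \eqref{eq:quad-id} holds
with
\begin{equation}\label{eq:Rsharp}
 R^\sharp=R-a^2+\frac\eps{16}\chi(\psi-\overline\psi)-\mathcal E,\qquad
 \mathcal E=DV+2uw+w^2-a^2\phi^2 .
\end{equation}

\subsubsection*{Dispersion and Nash errors}
Because $-\tau N+N^4+\eta^2=0$,
\begin{align*}
 e^{-i\Phi}D(be^{i\Phi})
 ={}&i(Nb_t-2\eta b_y)-6N^2b_{xx}\\
 &+i(\tau-4N^3)b_x+4iNb_{xxx}+b_{xxxx}+b_{tx}-b_{yy}.
\end{align*}
The second line is $O(NM^C)$. By the choice of $c$,
\[
 Nb_t-2\eta b_y=\sqrt2\,(Na_t-2\eta a_y)\phi .
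\]
For the second harmonic, $-4\tau N+16N^4+4\eta^2=12N^4$, and so
\[
 D(b^2\cos2\Phi)=12N^4b^2\cos2\Phi+O(N^3M^C).
\]
Its contribution to $DV$ cancels the term $\frac12b^2\cos2\Phi$ in
\eqref{eq:w-main}. Using $\abs u\le\La$ and \eqref{eq:profiles}, we obtain
\[
 \abs{\mathcal E}
 \lesssim(\abs{a_y}+\abs{a_{xx}}+\La\abs a)\abs\phi+M^C/N
 \le\La^CM^{-1/2}\chi\psi+M^C/N .
\]
Moreover, $\mathcal E$ vanishes off $\Sigma$.

\subsubsection*{Choice of parameters}
Choose $M$ and then $N$ so that
$\abs{\mathcal E}\le\frac\eps{16}\chi\psi+\frac\eps4$. By \eqref{eq:buffer}
and \eqref{eq:Rsharp}, we have $R^\sharp\ge\eps$ on $\Sigma$ and
$R^\sharp\le6\eps+\eps\psi$ everywhere. This proves \eqref{eq:quad-R}.
Lemma~\ref{lem:dec} and \eqref{eq:w-main} give
\[
 \norm{w(t)}_{L^2}^2\lesssim\norm{R(t)}_{L^1}+\La^C/M+M^C/N,\qquad
 \norm{w(t)}_{L^1}\lesssim\La M^{-1/2}+M^C/N .
\]
These bounds imply \eqref{eq:quad-w} after enlarging the two powers. The
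first bound in \eqref{eq:quad-G} follows in the same way, because
$\norm w_{L^\infty}\le M^C$. The second holds because $N\le\La^C$.
\end{proof}

\section{The periodic cubic step}\label{sec:cubic}

Here $\kappa=\pm1$ and $\Omega=\T^2$. For
$f=\sum_{n\in2\pi\Z}f_n(t,y)e^{inx}$, put
\[
 \norm f_{(p)}=\sup_t\Bigl\lVert\sum_n\abs{f_n(t,\cdot)}
 \Bigr\rVert_{L^p(\T)},\qquad
 \norm f_\A=\sum_n\langle n\rangle\norm{f_n}_{C^1_{t,y}} .
\]
The norms $\norm\cdot_{(p)}$ obey H\"older's inequality and dominate the
$C_tL^p$ norms. Up to constants, $\norm\cdot_\A$ is an algebra norm that
dominates $\norm\cdot_{1/3}$. Let $\cP=\partial_x^{-2}D$. If $\xi\neq0$ and
$\Phi=\xi x+\eta y+\tau t$, then for $b=b(t,y)$,
\begin{equation}\label{eq:symbol}
 e^{-i\Phi}\cP(be^{i\Phi})
 =\Bigl(\frac\tau\xi+\kappa\frac{\eta^2}{\xi^2}-\xi^2\Bigr)b
 +\frac1{i\xi}\Bigl(b_t+\frac{2\kappa\eta}\xi b_y\Bigr)
 -\frac\kappa{\xi^2}b_{yy}.
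\end{equation}

\begin{proposition}\label{prop:cubic}
Let $u,E$ be smooth and real, with zero $x$-mean and
$\norm u_\A+\norm E_\A\le\La$. Assume that $\supp_tE\Subset(0,T)$. There is
a smooth real $w$, with zero $x$-mean and $\supp_tw\subset\supp_tE$, such
that $w$ and
\[
 E^+=E+\cP w+\mathbb P_{x\neq0}\bigl((u+w)^3-u^3\bigr)
\]
satisfy
\begin{gather*}
 \norm{E^+}_{(1)}\lesssim\eps,\qquad
 \norm w_{(3)}^3\lesssim\norm E_{(1)}+\eps,\\
 \norm w_{(1)}\le\eps,\qquad \norm w_\A+\norm{E^+}_\A\le\La^C .
\end{gather*}
\end{proposition}

\begin{proof}
We first cut the error into layers of equal height. The modes of $E$ with
$\abs n>\La^2$ contribute at most $\eps$ to $\norm E_{(\infty)}$. Split the
other coefficients into the positive and negative parts of their real and
imaginary parts. This writes the rest of $-E$ as a sum of $O(\La^2)$ terms
$e(t,y)\cos(nx+\vartheta)$. Here $\kappa n>0$, $\vartheta$ is constant, and
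$e\ge0$ has Lipschitz norm $O(\La)$.

Let $\sigma=\La^{-3}$. Mollify each $e$, at a scale comparable to
$\La^{-4}$, to a function $\tilde e$ with $\abs{\tilde e-e}\le\sigma$. Fix a
smooth nondecreasing $g$ with $g=0$ on $(-\infty,0]$ and $g=1$ on
$[1,\infty)$. Consider the functions $g(\tilde e/\sigma-k)$ for integers
$k\ge2$. They are supported in $\{e>0\}$, and only $O(\La^4)$ of them are
nonzero. At each point at most one of them lies strictly between $0$ and
$1$, and the sum of their cubes is $e/\sigma+O(1)$.

After relabelling, we obtain triples $(\chi_j,n_j,\vartheta_j)$,
$0\le j<J_*\le\La^C$, with $0\le\chi_j\le1$ and
\begin{equation}\label{eq:layers}
\begin{gathered}
 \Bigl\lVert E+\sigma\sum_j\chi_j^3\cos(n_jx+\vartheta_j)
 \Bigr\rVert_{(\infty)}\lesssim\eps,\\
 \sigma\sum_j(\chi_j-\chi_j^3)\lesssim\eps,\qquad
 \sigma\sum_j\chi_j^3\lesssim\sum_n\abs{E_n}+\eps .
\end{gathered}
\end{equation}
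The derivatives of $\chi_j$ used below are bounded by $\La^C$. If $J_*=0$,
take $w=0$.

\subsubsection*{The strips}
Choose $\phi_*\in C_c^\infty(0,1)$ with
\[
 0\le\phi_*\le1,\qquad \int\phi_*^3\ge\frac12,\qquad
 \int(\phi_*-\phi_*^3)\le\frac\eps{J_*},
\]
and with derivatives up to order three bounded by $\La^C$. Let $\la>J_*$ be
a large power of $\La$. Let $\phi_j$ be the $1$-periodization of
$\phi_*(\la\cdot-j)$. These functions have disjoint supports. Define $K>0$
by
\[
 \tfrac34K^3\la^{-1}\int\phi_*^3=\sigma,\qquad\text{so that}\qquad
 K^3\simeq\sigma\la .
\]
For $\mu\in\N$, put
\[
 c=\la^{3/2},\qquad \theta=\mu(y-ct),\qquad b_j=\chi_j\phi_j(\theta).
\]
We have
$0\le b_j-b_j^3\le(\chi_j-\chi_j^3)\phi_j+(\phi_j-\phi_j^3)$ and
$K^3\overline{\phi_j}\lesssim\sigma$. By Lemma~\ref{lem:dec} and
\eqref{eq:layers}, we can fix $\mu\le\La^C$, independently of $\la$, so that
at every time
\begin{equation}\label{eq:strips}
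 K^3\sum_j\int(b_j-b_j^3)\,dy\lesssim\eps,\qquad
 K^3\sum_j\int b_j^3\,dy\lesssim\norm E_{(1)}+\eps .
\end{equation}
From now on, $O_*(X)$ denotes a quantity bounded by $\La^CX$, where $C$ is
independent of the power defining $\la$.

\subsubsection*{The phases}
Fix $j$ and omit it from the notation. Let $N\in2\pi\N$ be nearest to
$(\abs n/24)^{1/3}\la$. For $\eta$ to be chosen, set
\[
 \tau=N^3-\kappa\frac{\eta^2}N-\frac94K^2N,\qquad
 \Phi_{m,l}=m(Nx+\eta y+\tau t)-l(nx+\vartheta).
\]
Only the pairs $(1,0)$, $(2,1)$ and those in
\[
 \mathcal S=\{(3,0),(6,3),(4,1),(5,2),(3,2)\}
\]
will occur. Put $\zeta=N-ln/m$. Since $\kappa n=\abs n$, the coefficient of
$b$ in \eqref{eq:symbol} for the phase $\Phi_{m,l}$ is
\[
 p_{m,l}=\frac N\zeta\Bigl(N^2-\frac94K^2\Bigr)-m^2\zeta^2
 +\frac lm\,\frac{\abs n\eta^2}{N\zeta^2}.
\]
Thus $p_{1,0}=-\frac94K^2$. The equation $p_{2,1}=-\frac94K^2$ has a real
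solution $\eta$ with $\kappa\eta>0$ and
\[
 \eta^2=\frac{6N^5}{\abs n}\bigl(1+O_*(\la^{-1})\bigr).
\]
Round this solution to $2\pi\Z$. Since
$\partial_\eta p_{2,1}=O_*(\la^{-1/2})$, we get
\begin{equation}\label{eq:detuning}
\begin{gathered}
 p_{2,1}=-\tfrac94K^2+O_*(\la^{-1/2}),\qquad
 2\kappa\eta/\zeta=c+O_*(\la^{1/2}),\\
 p_{m,l}=N^2(1-m^2+6l/m)+O_*(\la).
\end{gathered}
\end{equation}
On $\mathcal S$ the factor $1-m^2+6l/m$ takes the values $-8$, $-32$,
$-27/2$, $-108/5$ and $-4$. Hence $\abs{p_{m,l}}\gtrsim\la^2$ there.

Write $\Phi=\Phi_{1,0}$ and $\Phi'=\Phi_{2,1}$. Since
$2\Phi-\Phi'=nx+\vartheta$,
\begin{equation}\label{eq:cube}
 (\cos\Phi+\cos\Phi')^3=\tfrac94(\cos\Phi+\cos\Phi')
 +\tfrac34\cos(nx+\vartheta)+\sum_{\mathcal S}c_{m,l}\cos\Phi_{m,l},
\end{equation}
with $c_{m,l}\in\{\frac14,\frac34\}$. Let $\Psi$ be the mean-zero periodic
primitive of $\frac34K^3\phi^3-\sigma$. Define
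\begin{gather*}
 W_j=Kb(\cos\Phi+\cos\Phi'),\qquad
 Y_j=-K^3b^3\sum_{\mathcal S}\frac{c_{m,l}}{p_{m,l}}\cos\Phi_{m,l},\\
 z_j=\frac1{\mu c}\chi^3\Psi(\theta)\,\partial_x\cos(nx+\vartheta),
\end{gather*}
and put $W=\sum_jW_j$ and $w=\sum_j(W_j+Y_j+z_j)$.

\subsubsection*{Dispersion error}
We have $b_y=O_*(\la)$, $b_{yy}=O_*(\la^2)$ and
\[
 b_t+cb_y=(\chi_t+c\chi_y)\phi=O_*(\la^{3/2}).
\]
The same bounds hold for $b^3$. By \eqref{eq:detuning}, the last two terms
of \eqref{eq:symbol} are $O_*(\la^{1/2})$ for each of our phases. At each
time they are supported in a set of $y$ of measure at most $1/\la$. Since
$K\lesssim\la^{1/3}$, it follows that, in $\norm\cdot_{(1)}$,
\[
 \cP(W_j+Y_j)=-\tfrac94K^3b(\cos\Phi+\cos\Phi')
 -K^3b^3\sum_{\mathcal S}c_{m,l}\cos\Phi_{m,l}+O_*(\la^{-1/6}).
\]

\subsubsection*{Oscillation error}
We have $\norm\Psi_{L^\infty}\lesssim1$ and
$\norm{\Psi'}_{L^1}+\norm{\Psi''}_{L^1}=O_*(\la)$. The main part of
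$\cP z_j$ arises when $\partial_x^{-1}\partial_t$ falls on $\Psi(\theta)$.
All other terms keep the factor $1/c$. Hence, in $\norm\cdot_{(1)}$,
\[
 \cP z_j=\bigl(\sigma\chi^3-\tfrac34K^3b^3\bigr)\cos(nx+\vartheta)
 +O_*(\la^{-1/2}).
\]

\subsubsection*{Nash error}
We have $\norm{w-W}_{(\infty)}=O_*(\la^{-1})$ and
$\norm W_{(p)}=O_*(\la^{1/3-1/p})$. Therefore
\[
 \norm{(u+w)^3-u^3-W^3}_{(1)}=O_*(\la^{-1/3}).
\]

The supports of the $W_j$ are disjoint, so $W^3=\sum_jW_j^3$. Adding the
three estimates and using \eqref{eq:cube} gives, in $\norm\cdot_{(1)}$,
\begin{align*}
 E^+={}&E+\sigma\sum_j\chi_j^3\cos(n_jx+\vartheta_j)\\
 &+\tfrac94K^3\sum_j(b_j^3-b_j)(\cos\Phi_j+\cos\Phi_j')+O_*(\la^{-1/6}).
\end{align*}
Take $\la$ to be a sufficiently large fixed power of $\La$. Then
\eqref{eq:layers} and \eqref{eq:strips} give the bounds for
$\norm{E^+}_{(1)}$ and $\norm w_{(3)}$. Also
$\norm w_{(1)}=O_*(\la^{-2/3})\le\eps$. All amplitudes and frequencies are
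bounded by powers of $\La$, which gives the bounds in $\A$.
\end{proof}

\section{The whole-space cubic step}

In this section $\kappa=-1$ and $z=(x,y)$. Put
\[
 \cH=\partial_x^4-\partial_y^2,\qquad \delta_\la z=(\la x,\la^2y),\qquad
 \abs z=(x^4+y^2)^{1/4},\qquad \rho=\log(1/\abs z).
\]
Homogeneity refers to the dilations $\delta_\la$, and
$\partial_x^i\partial_y^j$ has weight $i+2j$. If $h$ is homogeneous of
degree $-3$, then $\int f(\rho)h\,dz=\langle h\rangle\int_\R f$ for a
constant $\langle h\rangle$.

\subsection{A logarithmic profile}

\begin{lemma}\label{lem:log}
There is $B\in C_c^\infty(\{\abs z\le1/4\})$ with $\int B=1$ and the
following property. For each $r_0\in(0,1/4)$ there are real functions
$V_e\in C_c^\infty(\{\abs z\le1/4\})$, depending smoothly on $e\in[-1,1]$,
with $V_0=0$, such that $U_e=\partial_x^2V_e$ satisfies
\begin{gather}
 \norm{\cH V_e+U_e^3+eB}_{L^1}\lesssim\abs e^3+(\log(1/r_0))^{-1/2},
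 \label{eq:log-error}\\
 \norm{U_e}_{L^3}^3\lesssim\abs e,\qquad
 \abs{\partial_e\partial_xV_e}\lesssim1,\qquad
 \abs{\partial U_e}\lesssim\abs e\abs z^{-1-k}.\label{eq:log-size}
\end{gather}
Here $\partial$ is any derivative of weight $k\le2$. The constants do not
depend on $r_0$.
\end{lemma}

\begin{proof}
Let $\Gamma(x,y)=-\frac14\bigl(e^{\abs y\partial_x^2}\abs{\,\cdot\,}\bigr)(x)$,
where the heat semigroup acts on the absolute value function on $\R$. Then
$\Gamma$ is even in $x$, homogeneous of degree one and smooth off the
origin. Moreover,
\[
 \cH\Gamma=\delta_0,\qquad
 H:=-\partial_x^2\Gamma=\tfrac12(4\pi\abs y)^{-1/2}e^{-x^2/4\abs y}.
\]
For smooth $g$ we have, off the origin,
\[
 \cH(g(\rho)\Gamma)=\sum_{k=1}^4g^{(k)}(\rho)Q_k,
\]
where each $Q_k$ is even in $x$ and homogeneous of degree $-3$. Take $g=0$
near $-\infty$ and $g=1$ near $+\infty$. Then $g(\rho)\Gamma$ has compact
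support, and $\int\cH(g(\rho)\Gamma)=0$ gives $\langle Q_1\rangle=-1$. Put
\[
 c_0=\langle H^3\rangle>0,\qquad h=c_0Q_1+H^3,
 \qquad\text{so that }\langle h\rangle=0 .
\]

We next solve $\cH\Gamma_1=h$ off the origin. Choose
$\beta\in C_c^\infty(0,\infty)$ with $\int\beta(\varrho)\,d\varrho/\varrho=1$,
and let $F=\Gamma*(\beta(\abs z)h)$. Since $\beta(\abs z)h$ has integral
zero, the derivatives of $F$ of weight $k\ge0$ are $O((1+\abs z)^{-k})$.
Since $F$ is even in $x$, near the origin we have $F(z)-F(0)=O(\abs z^2)$
and $\partial_xF=O(\abs z)$. Therefore
\[
 \Gamma_1(z)=\int_0^\infty\bigl(F(\delta_{1/\varrho}z)-F(0)\bigr)\,d\varrho
\]
converges with all its derivatives, locally uniformly off the origin. It is
homogeneous of degree one, and
$\cH\Gamma_1=h\int\beta(\abs z/\varrho)\,d\varrho/\varrho=h$.

For $\rho\ge0$, let $g(\rho)=e(1+2c_0e^2\rho)^{-1/2}$. Then
\begin{gather*}
 g'=-c_0g^3,\qquad \abs{g^{(k)}}\lesssim\abs g^{2k+1},\qquad
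 0<\partial_eg\le1,\\
 \abs g\le\min\bigl(\abs e,(2c_0\rho)^{-1/2}\bigr),\qquad
 \int_0^\infty\abs g^3\,d\rho=\abs e/c_0 .
\end{gather*}
Fix a smooth $\psi$ equal to one on $[0,1/8]$ and to zero on
$[1/4,\infty)$. Define
\[
 B=\delta_0-\cH(\psi(\abs z)\Gamma),\qquad
 V_e=\psi(\abs z)\bigl(1-\psi(\abs z/r_0)\bigr)
 \bigl(g(\rho)\Gamma+g(\rho)^3\Gamma_1\bigr).
\]
The function $B$ is smooth, is supported in $\{1/8\le\abs z\le1/4\}$, and
has integral one. The derivatives of $V_e$ of weight $k$ are
$O(\abs g\abs z^{1-k})$. Together with the properties of $g$, this gives
\eqref{eq:log-size}.

In the region where both cutoffs equal one,
\[
 \cH V_e+U_e^3=g'Q_1+g^3h-g^3H^3+O(\abs g^5\abs z^{-3})
 =O(\abs g^5\abs z^{-3}),
\]
and the integral of the right side is $O(\abs e^3)$. On the outer annulus,
$V_e=e\psi\Gamma+O(\abs e^3)$ in $C^4$, so
$\cH V_e+U_e^3=-eB+O(\abs e^3)$. On the inner annulus the error is
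$O(\abs g\abs z^{-3})$, whose integral is $O((\log(1/r_0))^{-1/2})$. This
proves \eqref{eq:log-error}.
\end{proof}

\subsection{The perturbation}

\begin{proposition}\label{prop:plane-cubic}
Let $u,E\in C_c^\infty((0,T)\times\R^2)$ be real. For large $\la$ there is a
smooth real $W$, supported within distance $O(1/\la)$ of $\supp E$, such
that
\[
 w=\partial_x^2W,\qquad E^+=E+DW+(u+w)^3-u^3
\]
satisfy, as $\la\to\infty$,
\begin{gather*}
 \norm{E^+}_{C_tL^1}\to0,\qquad
 \norm w_{C_tL^3}^3\le C\norm E_{C_tL^1}+o(1),\\
 \norm w_{C_t(H^{s,0}\cap H^{s/2})}\to0\qquad(0\le s<1/2).
\end{gather*}
The constant $C$ is absolute.
\end{proposition}

\begin{proof}
Other constants in this proof may depend on $u$, $E$ and $s$. Apply
Lemma~\ref{lem:log} with $\log(1/r_0)=\la^8$. Let $\mathbf B$ be the
$\Z^2$-periodization of $B$. The symbol $\xi^4+\eta^2$ of $\cH$ vanishes
only at the origin, so there is a smooth periodic $\mathbf H$ with
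$\cH\mathbf H=\mathbf B-1$. For $j\in\Z^2$ put
$e_j(t)=\la^{-3}E(t,\delta_{1/\la}j)$, and define
\[
 W_p=\la^{-1}\sum_jV_{e_j(t)}(\delta_\la z-j),\qquad
 W_c=\la^{-4}E\,\mathbf H(\delta_\la z),\qquad W=W_p+W_c .
\]
The sum has $O(\la^3)$ nonzero terms, and their supports are disjoint. Let
$w_p=\partial_x^2W_p$ and $w_c=\partial_x^2W_c=O(\la^{-2})$. By scaling and
\eqref{eq:log-size},
\[
 \norm{w_p(t)}_{L^3}^3\le C\sum_j\abs{e_j(t)}
 \le C\norm{E(t)}_{L^1}+O(\la^{-1}).
\]

Decompose each $U_e$ smoothly into pieces supported where
$\abs z\simeq2^{-m}$. By \eqref{eq:log-size}, the corresponding part of
$w_p$ has $L^2$ norm $O(\la^{-2}2^{-m/2})$. An $x$-derivative costs
$\la2^m$, and a $y$-derivative costs $(\la2^m)^2$. Interpolating and summing
in $m$ gives
\[
 \norm{w_p}_{C_t(H^{s,0}\cap H^{s/2})}\lesssim\la^{s-2}\qquad(0\le s<1/2).
\]
The function $w_c$ obeys the same bound.

It remains to estimate $E^+$. We have
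$\partial_t\partial_xW_p=O(\la^{-3})$. By \eqref{eq:log-error} and the
smoothness of $E$, the following identities hold in $C_tL^1$:
\begin{align*}
 \cH W_p+w_p^3&=-E\,\mathbf B(\delta_\la z)+O(\la^{-1}),\\
 DW_c&=E\bigl(\mathbf B(\delta_\la z)-1\bigr)+O(\la^{-1}).
\end{align*}
Finally,
$\abs{(u+w)^3-u^3-w_p^3}\lesssim\abs{w_p}+\abs{w_p}^2+\la^{-2}$, and the
left side is supported in a fixed compact set. Its $C_tL^1$ norm is
therefore $O(\la^{-2})$. Summing these estimates gives
$\norm{E^+}_{C_tL^1}=O(\la^{-1})$.
\end{proof}

\section{Iteration}

Let $C_0\ge2$ be an absolute constant sufficiently larger than the
exponents in Propositions~\ref{prop:quad} and \ref{prop:cubic}. For a large
$\La_0$, put $\La_{q+1}=\La_q^{C_0}$. Those propositions will produce
increments $w_{q+1}$, supported in a fixed compact set, with
\begin{equation}\label{eq:increments}
\begin{gathered}
 \norm{w_{q+1}}_{1/3}\le\La_{q+1},\qquad
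 \norm{w_{q+1}}_{C_tL^1}\le\La_q^{-1}\qquad(q\ge0),\\
 \norm{w_{q+1}}_{C_tL^r}^r\lesssim\La_{q-1}^{-1}\qquad(q\ge1).
\end{gathered}
\end{equation}
For such functions, $\norm\cdot_{1/3}$ controls the $C_tW^{1/4,r}$ norm.
Let $\alpha=1/(6C_0^2)$ and $s_0=\alpha/4$. For $q\ge1$, interpolation gives
\[
 \norm{w_{q+1}}_{C_tW^{s_0,r}}
 \lesssim\La_{q-1}^{-(1-\alpha)/3+\alpha C_0^2}\le\La_{q-1}^{-1/8}.
\]
Hence $\sum_qw_q$ converges in $C_tW^{s_0,r}$, and its $C_tL^1$ norm is at
most $2/\La_0$.

\subsection{Periodic induction}

\begin{proof}[Proof of Theorem~\ref{thm:periodic}]
Put $u_0=\bar u$ and $E_0=\cP\bar u+\mathbb P_{x\neq0}(\bar u^r)$. Then
$\supp_tE_0\Subset J$.

Let $r=3$, and choose $\La_0\ge\norm{u_0}_\A+\norm{E_0}_\A$. Apply
Proposition~\ref{prop:cubic} to $(u_q,E_q)$ with $\La=\La_q$, and set
$u_{q+1}=u_q+w_{q+1}$ and $E_{q+1}=E^+$. The hypotheses are reproduced with
$\La_{q+1}$, and \eqref{eq:increments} holds. Moreover,
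\[
 Du_q+\partial_x^2(u_q^3)=\partial_x^2E_q,\qquad
 \norm{E_{q+1}}_{C_tL^1}\lesssim\La_q^{-1}.
\]

Let $r=2$, and put $R_0=\norm{E_0(t)}_{L^\infty(\T^2)}-E_0$. Then
$(u_0,R_0)$ is a Lipschitz subsolution. Choose
$\La_0\ge\norm{u_0}_{1/3}+\norm{R_0}_{1/3}$. Given $(u_q,R_q)$, apply
Proposition~\ref{prop:quad} with $\La=\La_q$, and set
\[
 u_{q+1}=u_q+w_{q+1},\qquad
 R_{q+1}=R^\sharp-\partial_x^{-1}G
 +\norm{\partial_x^{-1}G(t)}_{L^\infty(\T^2)} .
\]
This is a subsolution, because the last term depends only on $t$ and
$\partial_x^2\partial_x^{-1}G=\partial_xG$. The time support of the stress
does not grow. The operator $\partial_x^{-1}$ is convolution in $x$ with a
bounded function. So \eqref{eq:quad-R} and \eqref{eq:quad-G} give
\[
 \norm{R_{q+1}}_{C_tL^1}\lesssim\La_q^{-1},\qquad
 \norm{u_{q+1}}_{1/3}+\norm{R_{q+1}}_{1/3}\le\La_{q+1}.
\]
Now \eqref{eq:quad-w} yields \eqref{eq:increments}.

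In both cases $u_q\to u$ in $C_tW^{s_0,r}$, and hence $u_q^r\to u^r$ in
$C_tL^1$. The errors tend to zero in $C_tL^1$, so $u$ satisfies
\eqref{eq:local}. Every increment vanishes for $t\notin\supp_tE_0$. Taking
$\La_0>2/\nu$ completes the proof.
\end{proof}

\subsection{Whole-space induction}

\begin{proof}[Proof of Theorem~\ref{thm:plane}]
(i) Take $T$ and $K_0$ from Lemma~\ref{lem:forced}, and shrink $\cO$ to a
box with sides at most one. Let $R_0\in C_c^\infty(\cO)$ be nonnegative and
nonzero, with $\norm{\partial_xR_0}_{C_tH^6}\le1/2$. We construct
subsolutions $(u_q,R_q)$ of the form
\[
 u_q=U_q+Z_q,\qquad Z_q=Z[F_q],
\]
such that $\supp R_q\subset\supp R_0$ and
\begin{equation}\label{eq:plane-hyp}
 R_q\ge\La_q^{-1}\ \text{ on }\supp U_q,\qquad
 \norm{U_q}_{1/3}+K_0+\norm{R_q}_{1/3}\le\La_q .
\end{equation}
We start from $U_0=0$ and $F_0=-\partial_xR_0$.

Apply Proposition~\ref{prop:quad} to $(u_q,R_q)$ with $\La=\La_q$, and
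define
\begin{gather*}
 U_{q+1}=U_q+w_{q+1},\qquad F_{q+1}=F_q-G,\\
 z=Z_{q+1}-Z_q,\qquad R_{q+1}=R^\sharp-2U_{q+1}z .
\end{gather*}
By \eqref{eq:quad-G}, $\norm{F_{q+1}}_{C_tH^6}\le\frac12+\sum_j\La_j^{-6}\le1$,
so $Z_{q+1}$ is defined. It satisfies
\[
 Dz+\partial_x^2(2Z_qz+z^2)=-\partial_xG .
\]
Adding this to \eqref{eq:sub} and \eqref{eq:quad-id} gives the equation in
\eqref{eq:sub} for $(u_{q+1},R_{q+1})$.

We check the sign. Put $P=\La_q+\norm{w_{q+1}}_{L^\infty}$, so that
$\abs{U_{q+1}}\le P$. By Lemma~\ref{lem:forced},
$\norm z_{C_tL^2}\le K_0P^{-6}$. Interpolation with the $H^6$ bound gives
\[
 \norm z_{L^\infty}\lesssim\norm z_{C_tH^2}\lesssim K_0P^{-4}.
\]
Hence $\abs{2U_{q+1}z}\le\frac12\La_q^{-1}$ if $\La_0$ is large. By
\eqref{eq:quad-R} and \eqref{eq:plane-hyp}, $R^\sharp\ge\La_q^{-1}$ on
$\supp U_{q+1}$. Therefore $R_{q+1}\ge\frac12\La_q^{-1}$ on that set, and
$R_{q+1}=R^\sharp\ge0$ elsewhere. Together with \eqref{eq:quad-G}, this
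proves \eqref{eq:plane-hyp} at the next stage. We also have
$\norm{R_{q+1}}_{C_tL^1}\lesssim\La_q^{-1}$, and \eqref{eq:increments}
holds.

Thus $U_q$ converges in $C_tH^{s_0}$, with support in $\supp R_0$. The
sequence $Z_q$ converges in $C_tL^2$, and hence in $C_tH^5$. The limit of
$u_q$ is a weak solution with datum $u_{\rm in}$. As $\La_0\to\infty$, these
solutions tend to $Z[-\partial_xR_0]$ in $C_t(L^1+L^2)$. The functions
$Z[-\gamma\partial_xR_0]$, $0<\gamma\le1$, are pairwise distinct, because
$\partial_x^2R_0\neq0$. The set of solutions therefore has infinite closure,
so it is infinite.

(ii) Put $u_0=\partial_x^2\bar V$ and $E_0=D\bar V+u_0^3$. Apply
Proposition~\ref{prop:plane-cubic} repeatedly. At every stage,
$Du_q+\partial_x^2(u_q^3)=\partial_x^2E_q$. Let $\sigma_q\uparrow1/2$ be
positive. At step $q$, take $\la$ so large that the supports remain in the
interior of a fixed compact subset of $\cO$ and
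\begin{gather*}
 \norm{E_{q+1}}_{C_tL^1}\le2^{-q},\qquad
 \norm{w_{q+1}}_{C_tL^3}^3\le C\norm{E_q}_{C_tL^1}+2^{-q},\\
 \norm{w_{q+1}}_{C_t(H^{\sigma_q,0}\cap H^{\sigma_q/2})}\le2^{-q-2}\nu .
\end{gather*}
Then $u_q$ converges in all the stated spaces, and the limit satisfies
\eqref{eq:local}.
\end{proof}

\section{Rigidity and uniqueness on the plane}

\begin{proof}[Proof of Proposition~\ref{prop:rigid}]
The function $\widehat{u^2}$ is continuous on $[0,T]\times\R^2$. If
$u(0)=u(T)=0$, then \eqref{eq:Duhamel} gives
\[
 \int_0^Te^{-it\omega}\widehat{u^2}(t,\xi,\eta)\,dt=0\qquad(\xi\neq0).
\]
Take $\eta=0$ and let $\xi\to0$. This gives $\int_0^T\!\int u^2=0$. In the
second case, \eqref{eq:Duhamel} shows that $\widehat{u^2}$ vanishes for
$0<\abs\xi<c_0$. By continuity it vanishes at the origin, so
$\int u(t)^2=0$.
\end{proof}

\subsection{Linear and bilinear estimates}

From now on, $\kappa=1$ and $\omega=\xi^d-\eta^2/\xi$. For $N\in2^\Z$, let
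$f_N$ be the smooth Littlewood--Paley piece of $f$ with $\abs\xi\simeq N$.
Let $Q_{<L}$ and $Q_{\ge L}$ be complementary smooth cutoffs in the
modulation $\abs{\tau-\omega}$. Put
$\norm f_{X^b}=\norm{\langle\tau-\omega\rangle^b\widehat f\,}_{L^2(\R^3)}$.
The modulation cutoffs are uniformly bounded on $X^b$ and on
$L^\infty_tL^2$.

If three frequencies $k_j=(\xi_j,\eta_j)$ sum to zero, then $\sum\xi_j^d$ and
\[
 -\sum_j\frac{\eta_j^2}{\xi_j}
 =\frac{(\eta_1\xi_2-\eta_2\xi_1)^2}{\xi_1\xi_2\xi_3}
\]
both have the sign of $\xi_1\xi_2\xi_3$. This gives the nonresonance
inequality, due to Bourgain \cite{Bourgain} for $d=3$:
\begin{equation}\label{eq:resonance}
 \Bigl|\sum_j\omega(k_j)\Bigr|
 \gtrsim\abs{\xi_1\xi_2\xi_3}\max_j\abs{\xi_j}^{d-3}.
\end{equation}
The next lemma is a variant of the Strichartz estimates in \cite{Saut,GM}.

\begin{lemma}\label{lem:Strichartz}
For $0<\gamma\le1/8$ and $N\in2^\Z$,
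\[
 \norm{v_N}_{L^2_tL^\infty}\lesssim_\gamma
 N^{2d\gamma-(d-3)/4}\norm{v_N}_{X^{1/2-\gamma}} .
\]
In particular, $\norm{v_N}_{L^2_tL^\infty}\lesssim N^{3/4}\norm{v_N}_{X^{3/8}}$.
\end{lemma}

\begin{proof}
Let $K_N(t)$ be the kernel of $S(t)$, smoothly localized to
$\abs\xi\simeq N$. Integration in $\eta$ reduces $K_N$ to the two integrals
\[
 \abs t^{-1/2}\int_{\pm\xi>0}\abs\xi^{1/2}\varphi(\xi/N)
 e^{i(t\xi^d+\xi(x+y^2/4t))}\,d\xi,
\]
where $\varphi$ is supported away from zero. The trivial bound and van der
Corput's lemma give
\[
 \abs{K_N}\lesssim\min\bigl(N^{3/2}\abs t^{-1/2},N^{(3-d)/2}\abs t^{-1}\bigr)
 \le N^{4d\gamma-(d-3)/2}\abs t^{-1+4\gamma}.
\]
The inverse Fourier transform $k(t)$ of $\langle\cdot\rangle^{-1+2\gamma}$ is
$O(\abs t^{-2\gamma}e^{-\abs t/2})$. By Young's inequality, convolution with
$kK_N$ maps $L^2_tL^1$ to $L^2_tL^\infty$ with norm
$O(N^{4d\gamma-(d-3)/2})$. The lemma follows by $TT^*$.
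\end{proof}

Fix a small $\delta>0$. Put
\[
 b=\tfrac12+\delta,\qquad b'=\tfrac12-2\delta,\qquad
 x_N(f)=\norm{f_N}_{X^b},\qquad a_N(f)=\norm{f_N}_{L^\infty_tL^2}.
\]
Then $a_N\lesssim x_N$. Below, $C$ is absolute, while implicit constants may
depend on $\delta$ and $s$. For $d=3$ we use the bilinear Strichartz
estimate \cite[Section~2]{HHK}
\begin{equation}\label{eq:bilinear}
 \norm{f_{N_1}g_{N}}_{L^2(\R^3)}\lesssim(N_1/N)^{1/2}x_{N_1}(f)x_N(g),
 \qquad N_1\le N .
\end{equation}
Lemma~\ref{lem:Strichartz} also bounds the left side by a constant times
$N^{3/4}x_{N_1}(f)\norm{g_N}_{X^{3/8}}$. Interpolation gives, for
$N^{-3/2}\le N_1\le N$,
\begin{equation}\label{eq:bilinear2}
 \norm{f_{N_1}v_N}_{L^2(\R^3)}\lesssim
 N^{C\delta}(N_1/N)^{1/2}x_{N_1}(f)\norm v_{X^{b'}} .
\end{equation}

Fix $\psi\in C_c^\infty(-2,2)$ equal to one on $[0,1]$. For $0<T\le1$, put
\[
 \cB(f,g)=\psi(t)\int_0^tS(t-t')\,\mathbf 1_{[0,T]}(t')\,
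 \partial_x(fg)(t')\,dt' .
\]
We use two standard facts \cite[Section~2.6]{Tao}. First, the Duhamel
integral cut off by $\psi$ maps $X^{\beta-1}$ to $X^\beta$ for
$1/2<\beta\le1$. Second,
\[
 \norm{\mathbf 1_{[0,T]}v}_{X^{b'}}\lesssim T^\delta\norm v_{X^{1-b}} .
\]
For the sharp cutoff, the latter follows by interpolating its boundedness
on $H^{1-b}(\R)$ with the bound
$\norm v_{L^2(0,T)}\lesssim T^{1-b}\norm v_{H^{1-b}}$. By duality,
\begin{equation}\label{eq:dual}
 x_N(\cB(f,g))\lesssim T^\delta\sup_{\norm v_{X^{b'}}\le1}
 N\Bigl|\int fg\,v_N\Bigr| .
\end{equation}
Put $\theta_3=1+12\delta$ and $\theta_5=\frac12+20\delta$.
Lemma~\ref{lem:Strichartz} now gives the crude bounds
\begin{equation}\label{eq:crude}
\begin{aligned}
 x_N(\cB(f,g))&\lesssim T^\delta\min(N^{7/4},N^{\theta_d})
 \norm{fg}_{L^2_tL^1},\\
 \norm{\cB(f,g)_N}_{X^{5/8}}&\lesssim N^{7/4}\norm{fg}_{L^2_tL^1}.
\end{aligned}
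\end{equation}

To improve them, we decompose the right side of \eqref{eq:dual} into the
terms
\[
 I=N\Bigl|\int f_{N_1}g_{N_2}v_N\Bigr| .
\]
By symmetry we may assume that $N_1\le N_2$. Then $I=0$ unless
$N_2\simeq N$ or $N_1\simeq N_2\gg N$. Let $L$ be a small multiple of
$NN_1N_2^{d-2}$. By \eqref{eq:resonance}, the integral vanishes when
$Q_{<L}$ is applied to all three factors. Hence $I\lesssim I_1+I_2+I_3$,
where
\begin{equation}\label{eq:three}
\begin{aligned}
 I_1&=NL^{-b'}\norm{f_{N_1}g_{N_2}}_{L^2},\\
 I_2&=N\norm{Q_{\ge L}f_{N_1}}_{L^2}\,a_{N_2}(g)\,
 \norm{Q_{<L}v_N}_{L^2_tL^\infty},\\
 I_3&=NL^{-b}x_{N_2}(g)\norm{Q_{<L}f_{N_1}\,Q_{<L}v_N}_{L^2}.
\end{aligned}
\end{equation}

\subsection{The third-order smoothing estimate}

Let $d=3$ and $s>0$. Let $\norm f_Y$ be the least constant that bounds the
norms of $f$ in $L^2(\R^3)$ and $L^\infty_tL^2$ and satisfies
\[
 \norm{Q_{\ge L}f_N}_{L^2}\le\norm f_Y\bigl(N^{7/4}L^{-5/8}+L^{-4}\bigr)
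 \qquad(N\in2^\Z,\ L\ge1).
\]
Since $b<5/8$, we have $x_N(f)\lesssim\langle N\rangle^{7/4}\norm f_Y$. Put
\[
 \norm f_{[\theta]}=\norm f_Y
 +\sup_{N\ge1}\bigl(N^{-\theta}x_N(f)+N^sa_N(f)\bigr).
\]

\begin{proposition}\label{prop:smoothing}
Let $\delta$ be small in terms of $s$, and let $-s\le\theta\le\theta_3$. For
$N\ge1$,
\[
 x_N(\cB(f,g))\lesssim T^\delta N^{\theta-1/20}
 \norm f_{[\theta]}\norm g_{[\theta]} .
\]
\end{proposition}

\begin{proof}
Normalize both norms to one. By \eqref{eq:crude}, we may assume that $N$ is
large. We sum $I$ over three ranges of $N_1$.

Suppose that $N_1\ge N^{1/9}$. In $I_1$, place $f_{N_1}$ in
$L^2_tL^\infty$. In $I_3$, place $Q_{<L}v_N$ in $L^2_tL^\infty$. Since
$L\lesssim N_2^3$, Lemma~\ref{lem:Strichartz} gives
\begin{align*}
 I&\lesssim N_2^{C\delta}\Bigl(\frac N{N_1N_2}\Bigr)^{1/2}
 \bigl(x_{N_1}(f)a_{N_2}(g)+a_{N_1}(f)x_{N_2}(g)\bigr)\\
 &\lesssim N_2^{C\delta}\Bigl(\frac N{N_1N_2}\Bigr)^{1/2}
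 N_1^{-s}N_2^\theta .
\end{align*}
The last step uses $\theta+s\ge0$. The terms with $N_2\simeq N$ sum to
$O(N^{\theta-1/18+C\delta})$. The remaining terms are bounded by
\[
 \sum_{N_2\gg N}N^{1/2}N_2^{\theta-1-s+C\delta}\lesssim N^{\theta-1/2}.
\]
This sum converges because $s>0$ and $\delta$ is small.

Suppose next that $N^{-3/2}\le N_1<N^{1/9}$. Then $N_2\simeq N$ and
$L\simeq N_1N^2\gtrsim N^{1/2}$. Also $x_{N_1}(f)\lesssim N^{7/36}$ and
$a_{N_2}(g)\lesssim x_{N_2}(g)\lesssim N^\theta$. By \eqref{eq:bilinear} and
\eqref{eq:bilinear2},
\[
 I_1+I_3\lesssim N^{1+C\delta}L^{-1/2}(N_1/N)^{1/2}N^{7/36+\theta}
 \lesssim N^{\theta-1/4}.
\]
By the definition of $Y$,
\[
 I_2\lesssim N^{1+\theta+C\delta}\bigl(N_1^{7/4}L^{-5/8}+L^{-4}\bigr)
 \lesssim N^{\theta+C\delta}\bigl(N_1^{9/8}N^{-1/4}+N^{-1}\bigr)
 \lesssim N^{\theta-1/8+C\delta}.
\]
There are $O(\log N)$ such terms.

Finally, if $N_1<N^{-3/2}$, then \eqref{eq:bilinear} gives
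\[
 I\lesssim N\norm{f_{N_1}g_{N_2}}_{L^2}\lesssim(NN_1)^{1/2}N^\theta .
\]
These terms sum to $O(N^{\theta-1/4})$. The proposition now follows from
\eqref{eq:dual}.
\end{proof}

\subsection{Uniqueness}

\begin{proof}[Proof of Theorem~\ref{thm:unique}]
Let $u$ and $u'$ be solutions with datum $u_{\rm in}$. Constants may depend
on their norms in $C_tH^{s,0}$. It suffices to prove that $u=u'$ on $[0,T]$
for some $T\le1$ depending only on these norms, since the argument can then
be repeated.

By \eqref{eq:Duhamel}, the function $\psi S(t)u_{\rm in}-\cB(u,u)$ equals
$u$ on $[0,T]$. Outside $[0,T]$ it is $\psi$ times a free solution. It is
therefore bounded in $L^\infty(\R;H^{s,0})$, uniformly in $T$. We denote this
extension again by $u$, and we extend $u'$ in the same way. Then $w=u-u'$
satisfies
\[
 w=-\cB(u+u',w).
\]

\subsubsection*{Third order}
The free part of $u$ satisfies $x_N\lesssim\langle N\rangle^{-s}$, and it
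decays rapidly in the modulation. So \eqref{eq:crude} gives
\[
 \norm u_{[\theta_3]}\lesssim1,\qquad
 \norm w_Y\lesssim\norm w_{L^\infty_tL^2}.
\]
By Proposition~\ref{prop:smoothing}, a bound for $\norm u_{[\theta]}$
implies a bound for $\norm u_{[\theta']}$, where
$\theta'=\max(\theta-\frac1{20},-s)$. After finitely many steps,
$\norm u_{[-s]}\lesssim1$, and the same holds for $u'$. In particular,
$m=\norm w_{[-s]}$ is finite.

Proposition~\ref{prop:smoothing} and \eqref{eq:crude} now give
\[
 x_N(w)\lesssim T^\delta m\min\bigl(N^{7/4},N^{-s-1/20}\bigr).
\]
Summing over $N$, we get
$\norm w_Y\lesssim\norm w_{L^\infty_tL^2}\lesssim T^\delta m$. Hence
$m\lesssim T^\delta m$, and $w=0$ if $T$ is small.

\subsubsection*{Fifth order}
Put
\[
 \norm f_*=\norm f_{L^\infty_tL^2}
 +\sup_N\langle N\rangle^{-\theta_5}x_N(f).
\]
By \eqref{eq:crude}, $\norm{u+u'}_*\lesssim1$ and
$\norm w_*\lesssim\norm w_{L^\infty_tL^2}$. Let $\norm f_*=\norm g_*=1$ and
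$N\ge1$.

If $N_1\le N^{-8/5}$, then $N_2\simeq N$, and Lemma~\ref{lem:Strichartz}
gives
\[
 I\lesssim N\norm{f_{N_1}}_{L^2_tL^\infty}\,a_{N_2}(g)\lesssim NN_1^{3/4}.
\]
Otherwise we use \eqref{eq:three} with $L\simeq NN_1N_2^3$.
Lemma~\ref{lem:Strichartz} gives
\[
 \norm{g_{N_2}}_{L^2_tL^\infty}\lesssim N_2^{C\delta},\qquad
 \norm{Q_{<L}v_N}_{L^2_tL^\infty}\lesssim N^{-1/2+C\delta}.
\]
Since $N\lesssim N_2$, it follows that
\[
 I\lesssim N_2^{C\delta}(NN_2)^{1/2}L^{-1/2}
 \simeq N_1^{-1/2}N_2^{-1+C\delta}.
\]
Each of the two ranges sums to $O(N^{-1/5+C\delta})$. Combining this with
\eqref{eq:dual} and \eqref{eq:crude}, we obtain
\[
 x_N(w)\lesssim T^\delta\min\bigl(N^{7/4},N^{-1/10}\bigr)
 \norm w_{L^\infty_tL^2}.
\]
Summing over $N$ shows that $w=0$ if $T$ is small.
\end{proof}

\end{document}
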